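\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{Sharp H\"older regularity for degenerate Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension $n\ge4$, the optimal H\"older exponent for the equation $\det Du=f$ when the density $f\ge0$ is allowed to vanish. If $f\in C^\alpha$ with $0<\alpha<1$, there is a solution in $C^{1,\beta}$ for each $\beta<\alpha/(3-\alpha)$, and in general there is none for $\beta>\alpha/(3-\alpha)$. The existence statement holds for all $n\ge2$, and so does the failure of the full derivative gained in the Dacorogna--Moser theorem.
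\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to find the best regularity that can be guaranteed for a solution of the prescribed Jacobian equation
\begin{equation}\label{eq:J}
\det Du=f\quad\text{in }\Omega
\end{equation}
with a degenerate H\"older density. Here $\Omega\subset\R^n$ is bounded and open, $n\ge2$, and $u:\Omega\to\R^n$. Degenerate means that $f\ge0$, with nothing assumed about the zero set of $f$. We impose no boundary condition.

For strictly positive $f$ the answer is due to Dacorogna and Moser \cite{DM}. They showed that for $0<\alpha<1$
\begin{equation}\label{eq:DM}
f\in C^\alpha,\quad \inf f>0\quad\Longrightarrow\quad\text{\eqref{eq:J} has a solution }u\in C^{1,\alpha}.
\end{equation}
Cupini, Dacorogna and Kneuss \cite{CDK} later removed the positivity assumption; see also the book \cite{Book}. They obtained solutions $u\in C^k$ of the Dirichlet problem for $f\in C^k$, $k\ge1$. Their theorem gains no regularity and does not reach $C^\alpha$ data. It leaves open how much of \eqref{eq:DM} survives when $f$ vanishes.

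Negative results are known for merely continuous data. Burago and Kleiner \cite{BK} and McMullen \cite{Mc} ruled out bi-Lipschitz solutions, and Tak\'a\v c \cite{T} ruled out Lipschitz ones. Very recently Suragan \cite{S} found a continuous sign-changing $f$ with no $W^{1,n}_{\rm loc}$ solution, answering a question of Coifman, Lions, Meyer and Semmes \cite{CLMS}. He exploits the loss of ellipticity of the linearized equation as $\det Du\to0$. The same degeneracy is the difficulty here: near a zero of $f$, equation \eqref{eq:J} is a transport equation along the level curves of $(u_1,\ldots,u_{n-1})$.

Our approach is to choose these curves so that the integrals of $f$ along them are smoother than $f$. We start from the translates of one random curve. That such curves regularize is an idea of Catellier and Gubinelli \cite{CG}, which Gerencs\'er \cite{Ge} took up for differentiable noise. We also use the randomness of the slope, in the spirit of velocity averaging \cite{GLPS}. The errors still accumulate along the curves, and the new ingredient is a feedback rule that cancels them by adjusting the spacing of the curves at every scale. For the converse we show that there are too few families of $C^{1,\beta}$ curves to cancel a suitable random density. This is an entropy argument in the tradition of Vitushkin \cite{V}, carried out by chaining \cite{D}.

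Here is what we prove.
\begin{thm}\label{thm:main}
Let $n\ge2$ and $0<\alpha<1$.
\begin{enumerate}
\item If $0<\beta<\alpha/(3-\alpha)$, then for every nonnegative $f\in C^\alpha(\overline\Omega)$ equation \eqref{eq:J} has a solution $u\in C^{1,\beta}(\overline\Omega;\R^n)$.
\item There are $\beta_*<\alpha$ and a nonnegative $f\in C^\alpha(\R^n)$ with compact support such that, for every $\beta>\beta_*$, equation \eqref{eq:J} has no $C^{1,\beta}$ solution in any neighbourhood of the origin. If $n\ge4$, one can take
\[
\beta_*=\frac{\alpha}{3-\alpha}.
\]
\end{enumerate}
\end{thm}
Part (2) is local, so it also limits the regularity in the Dirichlet problem and for data of arbitrary sign. We do not decide the endpoint $\beta=\alpha/(3-\alpha)$, and our proof of part (1) needs $f\ge0$. For $n=2,3$ our two bounds do not meet; see Remark \ref{rem:low}.

\section{Preliminaries}
Put $d=n-1$ and write points of $\R^n$ as $(x,z)\in\R^d\times\R$. In this section $\beta,\eps\in(0,1)$ are fixed, $t>0$ is small, and
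\[
s=1+\beta,\qquad \rho=t^{1-\eps}.
\]
Implicit constants never depend on $t$. The symbol $O(t^\infty)$ means $O(t^N)$ for every $N$, and $\psi_t=t^{-d}\psi(\cdot/t)$.

Take a Brownian motion $W$ in $\R^d$ started at time $-2$, with filtration $\F_a$ and conditional expectations $\E_a$. Our random curve is
\[
\gamma(z)=\int_{-2}^z(z-\tau)^{\beta+1/2}\ud W_\tau,\qquad 0\le z\le1.
\]
Its derivative is a Riemann--Liouville fractional Brownian motion of index $\beta$. Hence almost surely $\gamma\in C^{1,\beta_0}$ for all $\beta_0<\beta$.

\begin{lem}\label{lem:var}
Let $-2\le a<z<z'$. Given $\F_a$, the vector $\gamma(z)$ is Gaussian with covariance $(2s)^{-1}(z-a)^{2s}I$. Given $\F_a$ and $\gamma(z)$, the vector $\gamma(z')$ is Gaussian with covariance $vI$, where $v\gtrsim(z'-z)^2(z-a)^{2\beta}$.
\end{lem}
\begin{proof}
Only the bound for $v$ needs an argument. With $p=z-a$ and $h=z'-z$,
\[
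v=\frac{h^{2s}}{2s}+\min_{c\in\R}\int_0^p\tau^{2s-1}\big((1+h/\tau)^{\beta+1/2}-c\big)^2\ud\tau.
\]
If $h\ge p$, the first term suffices. If $h<p$, the decreasing function $(1+h/\tau)^{\beta+1/2}$ drops by $\gtrsim h/p$ between $p/2$ and $3p/4$. So it differs from $c$ by $\gtrsim h/p$ on one of $[p/4,p/2]$ and $[3p/4,p]$, and the integral is $\gtrsim p^{2s}(h/p)^2$.
\end{proof}

We call a function $c$ on $\R^d$ \emph{slow} if $|\partial^\nu c|\lesssim_\nu\rho^{-|\nu|}$ for all $\nu$. We call $G$ \emph{fast} if $|G|\lesssim1$ and $\widehat G$ is supported in $\{1/2\le t|\xi|\le2\}$. A map $\Phi:\R^d\to\R^d$ is \emph{admissible} if $D\Phi$ is slow and $|D\Phi-I|\le1/2$ in operator norm. Such a map is a diffeomorphism, and $D(\Phi^{-1})$ is slow too.

\begin{lem}\label{lem:avg}
Let $\rho^{1/s}\le L\le1$. Let $T\subset[0,1]$ be a closed interval of length at most $2L$, and let $-2\le a_0\le\min T-L$. Suppose that
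\[
H(x,z)=c(x,z)\,G(\Phi(x,z),z)
\]
is $\F_{a_0}$-measurable, where $c$ is slow, $G$ is fast and $\Phi$ is admissible in the first variable, with deterministic constants uniform in $z$. Then $X(z)=\int_{T\cap[0,z]}H(\gamma(\zeta),\zeta)\ud\zeta$ satisfies
\begin{align*}
\E_{a_0}X(1)&=O(t^\infty),\\
\E_{a_0}|X(1)|^2&\lesssim\rho L^{-\beta}\,\E_{a_0}\int_T|H(\gamma(z),z)|^2\ud z+O(t^\infty),\\
\E_{a_0}\sup_z|X(z)|^{2p}&\lesssim_p(\rho L^{1-\beta})^p,\qquad p\ge1.
\end{align*}
\end{lem}
\begin{proof}
We may treat $H$ as deterministic. Let $Z$ be Gaussian with covariance $vI$, $v\gtrsim\rho^2$, and let $q$ be the density of $\Phi(Z,z)$. Then $\|\partial^\nu((c\circ\Phi^{-1})q)\|_1\lesssim_\nu\rho^{-|\nu|}$. Also $G=t^{2N}\Delta^NG_N$ with $|G_N|\lesssim_N1$. Integration by parts gives $\E H(Z,z)=O(t^\infty)$.

With Lemma \ref{lem:var} this proves the first estimate. It also shows that, for $a_0\le a<z<z'$,
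\begin{equation}\label{eq:dec}
\E_a\big[H(\gamma(z),z)H(\gamma(z'),z')\big]=O(t^\infty)\quad\text{if }z'-z\ge\rho(z-a)^{-\beta}.
\end{equation}
Take $a=a_0$ and expand $|X(1)|^2$. The pairs not covered by \eqref{eq:dec} satisfy $|z'-z|\le\rho L^{-\beta}$, so Cauchy--Schwarz gives the second estimate.

For the third we use the John--Nirenberg inequality, as L\^e \cite{Le} does for similar integrals. For $a\in T$, \eqref{eq:dec} and $|H|\lesssim1$ give
\[
\E_a|X(1)-X(a)|^2\lesssim\int_a^{a+2L}\rho(z-a)^{-\beta}\ud z+O(t^\infty)\lesssim\rho L^{1-\beta}=:\Lambda^2.
\]
Partition $T$ by points $z_0<\cdots<z_l$ with gaps at most $\Lambda$, and put $N_j=\E_{z_j}X(1)$. Then $|N_j-X(z_j)|\lesssim\Lambda$, and hence $\E_{z_j}|N_l-N_{j-1}|\lesssim\Lambda$ for $1\le j\le l$. By the John--Nirenberg inequality for martingales \cite{Ga}, this last condition implies $\E_{z_0}\max_j|N_j-N_0|^{2p}\lesssim_p\Lambda^{2p}$. Since $X(z_0)=0$ and $X$ varies by $O(\Lambda)$ between consecutive points, we are done.
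\end{proof}

The next lemma is where positivity of the density is used.

\begin{lem}\label{lem:pos}
Let $f,\sigma$ be functions on $\R^d$ with $0\le f\le1$, $0<\sigma\le1$ and $|\nabla\sigma|\lesssim\sigma/\rho$. Let $\Phi$ be admissible, and let $Z$ be Gaussian with covariance $vI$, $v\gtrsim\rho^2$. If $\psi$ is bounded and rapidly decreasing, then
\[
\E\big(\sigma\cdot\psi_t*f\big)(\Phi(Z))=\Big(\int\psi+O(t^{\eps/2})\Big)\E(\sigma f)(\Phi(Z))+O(t^\infty).
\]
\end{lem}
\begin{proof}
Let $q$ be $\sigma$ times the density of $\Phi(Z)$. The left side is $\iint\psi_t(h)q(x+h)f(x)\ud x\ud h$, and $\E(\sigma f)(\Phi(Z))=\int qf$. At a cost of $O(t^\infty)$ we may restrict these integrals to
\[
|h|\le t^{1-\eps/4},\qquad|\Phi^{-1}(x)-\E Z|\le t^{-\eps/4}\sqrt v.
\]
There $|\nabla\log q|\lesssim t^{-\eps/4}/\rho$ on the segment from $x$ to $x+h$. Thus $q(x+h)=(1+O(t^{\eps/2}))q(x)$, and the claim follows because $f\ge0$.
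\end{proof}

We now prepare the counterexample. Fix
\begin{equation}\label{eq:mu}
0<\mu<\min\{1,\,2\beta,\,d\beta/s\},
\end{equation}
and put
\[
J=\lfloor t^{-\mu}\rfloor,\qquad\ell=(Jt)^{1/s},\qquad Q=[-\ell,\ell]^d.
\]
As $t\to0$ we have $\ell\to0$ and $\ell/t\to\infty$. Let $\mathcal V$ be the set of maps $V:Q\to\R^d$ with
\[
|V(x)-x|\le\ell/4,\qquad|DV-I|\le1/2,\qquad[DV]_{C^\beta}\le1.
\]
Each such map is bi-Lipschitz, and its image contains $\frac34Q$ by the contraction principle.

Choose a nonzero $\phi\in C_c^\infty((0,1)^d)$ with $0\le\phi\le1$. Choose $\omega\in C_c^\infty(B(0,R))$, for some $R$, with $\omega\ge1$ on $B(0,2\sqrt d)$ and with vanishing moments of orders $0$ and $1$. Given signs $e_{j,a}$ and $\theta_b$, define
\[
G_j(x)=\sum_ae_{j,a}\,\phi(x/t-a),\qquad\Theta_\theta(y)=\sum_b\theta_b\,\omega(y/t-b).
\]
Here $0\le j<J$, the index $a\in\Z^d$ satisfies $t(a+[0,1]^d)\subset Q$, and $b\in(2R+2\sqrt d)\Z^d$ satisfies $tb\in\frac12Q$. For $\bV=(V_j)\in\mathcal V^J$ set
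\[
S(\bV,\theta)=\sum_j\int_QG_j(x)\,\Theta_\theta(V_j(x))\ud x.
\]
Distances in $\mathcal V^J$ are measured in the supremum norm.

\begin{lem}\label{lem:signs}
There are $c,\tau_0>0$ such that, for all small $t$, the signs $e_{j,a}$ can be chosen with the following property. For each $\bV\in\mathcal V^J$ there is $\theta$ such that
\[
S(\bV',\theta)\ge c\sqrt J\,\ell^d\quad\text{for all }\bV'\in\mathcal V^J\text{ with }\|\bV'-\bV\|_\infty\le\tau_0t.
\]
\end{lem}
\begin{proof}
Choose the $e_{j,a}$ independently and uniformly. Put $M=(\ell/t)^d=J^{d/s}t^{-d\beta/s}$. There are $\approx M$ indices $a$ and $\approx M$ indices $b$.

By Kolmogorov and Tikhomirov \cite{KT}, for $0<\tau\le1$ the unit ball of $C^{1,\beta}([-1,1]^d)$ is covered by $\exp(C\tau^{-d/s})$ balls of radius $\tau$ in the supremum norm. If $V\in\mathcal V$, then $V(\ell\,\cdot)$ is a bounded affine map plus $\ell^s=Jt$ times a map of bounded $C^{1,\beta}$ norm. So for $t\le\tau\le1$ there is a $\tau t$-net $\mathcal N_\tau\subset\mathcal V^J$ with
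\begin{equation}\label{eq:ent}
\log\#\mathcal N_\tau\lesssim J\big((J/\tau)^{d/s}+\log(1/t)\big)\lesssim M\cdot Jt^{d\beta/s}\tau^{-d/s}.
\end{equation}

Fix $\bV$ and write $S(\bV,\theta)=\sum_b\theta_bS_b$. Each $S_b$ is a linear combination of the $e_{j,a}$ with coefficients $O(t^d)$. By the spacing of the indices $b$, each $e_{j,a}$ occurs in at most one $S_b$, so the $S_b$ are independent. For given $j$ and $b$, only boundedly many $a$ occur. The one whose cube contains $V_j^{-1}(tb)$ has a coefficient $\gtrsim t^d$. Hence $\E S_b^2\approx Jt^{2d}$.

By the Paley--Zygmund inequality, $|S_b|\gtrsim\sqrt Jt^d$ with probability bounded below. Chernoff's bound then gives $c,c'>0$ such that
\begin{equation}\label{eq:big}
\max_\theta S(\bV,\theta)=\sum_b|S_b|\ge2c\sqrt J\,\ell^d
\end{equation}
with probability at least $1-e^{-c'M}$. Since $Jt^{d\beta/s}\to0$, for any fixed $\tau_0$ the bound \eqref{eq:big} holds for all $\bV\in\mathcal N_{\tau_0}$ with probability tending to one.

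Next let $\|\bV-\bV'\|_\infty\le3\tau t$. Then $S(\bV,\theta)-S(\bV',\theta)$ is a combination of $O(JM)$ signs with coefficients $O(\tau t^d)$. In particular it is always $O(\tau J\ell^d)$. By Hoeffding's inequality and \eqref{eq:ent}, outside an event of probability $e^{-M}$ we have
\begin{equation}\label{eq:link}
|S(\bV,\theta)-S(\bV',\theta)|\lesssim\sqrt J\,\ell^d\Big(\tau+\tau^{1-d/(2s)}(Jt^{d\beta/s})^{1/2}\Big)
\end{equation}
for all $\theta$ and all such pairs in $\mathcal N_\tau\times\mathcal N_{\tau/2}$. Fix signs for which \eqref{eq:big} holds on $\mathcal N_{\tau_0}$ and \eqref{eq:link} holds for the $O(\log(1/t))$ values $\tau=2^{-l}\tau_0\in[\tau_0J^{-1/2},\tau_0]$.

The second term in the bracket of \eqref{eq:link} is monotone in $\tau$. At the two ends of this range it equals, up to factors depending on $\tau_0$,
\[
(Jt^{2\beta})^{d/(4s)}\qquad\text{and}\qquad(Jt^{d\beta/s})^{1/2}.
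\]
By \eqref{eq:mu}, both are bounded by a positive power of $t$.

Given $\bV$, take a nearest $\bV^*\in\mathcal N_{\tau_0}$ and a maximizing $\theta$ for $\bV^*$. Given $\bV'$ as in the statement, pass from $\bV^*$ to $\bV'$ through the points of $\mathcal N_{\tau_0/2},\mathcal N_{\tau_0/4},\ldots$ nearest to $\bV'$. Use \eqref{eq:link} down to $\tau\approx\tau_0J^{-1/2}$, and the bound $O(\tau J\ell^d)$ for the last step. This gives
\[
|S(\bV',\theta)-S(\bV^*,\theta)|\le(C\tau_0+o(1))\sqrt J\,\ell^d,
\]
with $C$ independent of $\tau_0$. It remains to take $\tau_0<\min\{1,c/C\}$.
\end{proof}

\begin{rem}
The dimension affects our exponents only through \eqref{eq:mu}. If $n\ge4$ and $\beta<1/2$, then $d/s>2$, so $\mu$ may be taken arbitrarily close to $2\beta$.
\end{rem}

\section{Proof of the main result}
The two parts of Theorem \ref{thm:main} are proved independently. Observe that $\beta<\alpha/(3-\alpha)$ is equivalent to $\alpha>3\beta/(1+\beta)$.

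\subsection{The case of small exponents}
Fix $0<\beta_0<\beta<\alpha/(3-\alpha)$ and $s=1+\beta$. We shall construct a solution in $C^{1,\beta_0}$. Extend $f$ to a nonnegative compactly supported $C^\alpha$ function, rescale, and periodize. We may thus assume that $f:\R^n\to[0,1]$ is $\Z^d$-periodic in $x$ and $[f]_{C^\alpha}\le1$. It suffices to solve \eqref{eq:J} on $\R^d\times[0,1]$.

We look for a family of curves $z\mapsto(Y(y,z),z)$, $y\in\R^d$, with $|\partial_yY-I|\le1/2$, such that both $Y$ and
\begin{equation}\label{eq:U}
U(y,z)=\int_0^zf(Y(y,\zeta),\zeta)\det\partial_yY(y,\zeta)\ud\zeta
\end{equation}
are $C^{1,\beta_0}$. Then the formula $u(Y(y,z),z)=(y,U(y,z))$ defines a $C^{1,\beta_0}$ map, and $\det Du=\partial_zU/\det\partial_yY=f$.

\medskip\noindent\emph{Parameters.}
Since $\alpha>3\beta/s$, there is $\lambda$ with
\[
1-\alpha<\lambda<\min\{(\alpha-2\beta)/\beta,\ 1/s\}.
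\]
The construction runs over stages $k>k_0$. The integer $k_0$ is large and is chosen last; no constant depends on it until the final step. At stage $k$ we write
\[
t=2^{-k},\quad\rho=t^{1-\eps},\quad r=t^{1+\eps},\quad L=t^\lambda,\quad\delta=\rho^\alpha,
\]
adding a subscript when several stages occur together. By the choice of $\lambda$ we can fix $0<\eps\le(\beta-\beta_0)/10$ such that
\begin{equation}\label{eq:par}
\delta L/t\le t^\eps,\qquad\rho\,\delta L^{-\beta}t^{1-2s}\le t^\eps,\qquad L^s\ge\rho.
\end{equation}
Put $m=5+\lceil1/\eps\rceil$. For a function $M$ of $y$, let
\[
|M|_j(y)=\Big(\sum_{|b|\le j}r^{2|b|}|\partial^bM(y)|^2\Big)^{1/2},\qquad\|M\|_j=\sup_y|M|_j(y).
\]

Let $\varphi$ be a real Schwartz function on $\R^d$ with $\widehat\varphi=1$ for $|\xi|\le1$ and $\widehat\varphi=0$ for $|\xi|\ge2$. Set $f_k=\varphi_t*f$, with convolution in $x$ only. Then
\[
f_k-f_{k-1}=\dv_xF_k,\qquad F_k=t\,\psi_t*f,
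\]
where $\psi$ is a fixed Schwartz vector field with spectrum in $\{1/2\le|\xi|\le2\}$. Put
\[
g=\Psi_t*f,\qquad\Psi(x)=\sup_{|x'-x|\le1}\ \max_{|\nu|\le m+1}\big(|\partial^\nu\varphi|+|\partial^\nu\psi|\big)(x').
\]

Let $\bar f$ be the convolution of $f$, in all $n$ variables, with a standard nonnegative mollifier supported in $B(0,\rho)$. Define $\sigma=\delta/(\delta+\bar f)$. Since $|D^j\bar f|\lesssim_j\delta\rho^{-j}$ for $j\ge1$, we have $|D^j\sigma|\lesssim_j\sigma\rho^{-j}$. H\"older continuity gives $\delta+\bar f\approx\delta+f\approx\delta+g$, so $\sigma g\approx\min\{g,\delta\}$. Using also $\int\psi=0$, we obtain
\begin{equation}\label{eq:size}
t^{|\nu|-1}|\partial_x^\nu F_k|+t^{|\nu|}|\partial_x^\nu(\sigma f_k)|\lesssim\sigma g\lesssim\delta,\qquad|\nu|\le m.
\end{equation}

\medskip\noindent\emph{The curves.}
Take $0\le\chi\in C_c^\infty(-1,1)$ whose integer translates sum to one. Let $\chi_i(z)=\chi(z/L-i)$ for $0\le i\le\lceil1/L\rceil$. Starting from $\Phi_{k_0}(x,y,z)=x+y$, define
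\begin{equation}\label{eq:Phi}
\Phi_k=\Phi_{k-1}+w_k,\qquad w_k=\sigma(\Phi_{k-1},z)\sum_i\chi_i(z)\,\wt\eta_i(y),
\end{equation}
and put $Y_k(y,z)=\Phi_k(\gamma(z),y,z)$. The \emph{controls} $\wt\eta_i$ of stage $k$ are smooth periodic random vector fields, specified below. They will always satisfy
\begin{equation}\label{eq:ctrl}
\wt\eta_i\text{ is }\F_{(i-4)L}\text{-measurable},\qquad\|\wt\eta_i\|_{m+1}\lesssim t^{s-3\eps}.
\end{equation}

We note two consequences. First, for $z\in\operatorname{supp}\chi_i$ the map $\Phi_{k-1}(\cdot,\cdot,z)$ is $\F_{(i-2)L}$-measurable. Indeed, if the control with index $i'$ from a stage $j<k$ is active at $z$, then $(i'-1)L_j\le(i+1)L$, and so $(i'-4)L_j\le(i-2)L$.

Second, we claim that
\begin{equation}\label{eq:w}
|\partial_x^a\partial_y^bw_k|\lesssim_at^{s-3\eps}\rho^{-|a|}r^{-|b|},\qquad|b|\le m+1.
\end{equation}
This is clear for $a=b=0$, and we induct on $|a|+|b|$. By the induction hypothesis, every derivative $\partial_x^{a'}\partial_y^{b'}\Phi_{k-1}$ of lower positive order is $O(\rho^{1-|a'|}r^{-|b'|})$. The derivative of full order enters the chain rule linearly, with a factor $O(1/\rho)$. Moreover $(\rho_k/\rho_j)^{|a|}(r_k/r_j)^{|b|}\le\rho_k/\rho_j$ for $j<k$. So the best constants $C_k$ in \eqref{eq:w} satisfy
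\[
C_k\lesssim1+\sum_{k_0<j<k}t_j^{s-3\eps}\rho_j^{-1}C_j.
\]
The coefficients $t_j^{\beta-2\eps}$ are summable, and the discrete Gronwall inequality proves \eqref{eq:w}.

For $0\le\theta\le1$ write $\Phi^\theta=\Phi_{k-1}+\theta w_k$ and $P^\theta=\adj\partial_y\Phi^\theta$. Summing \eqref{eq:w} over the stages shows that $\partial_x\Phi^\theta$, $\partial_y\Phi^\theta$ and $P^\theta$ are within $O(2^{-\eps k_0})$ of $I$. It also shows that their derivatives of order $(a,b)\ne0$, $|b|\le m$, are $O(t^{\beta-4\eps}\rho^{-|a|}r^{-|b|})$, since these sums are dominated by their last terms.

Hence, as functions of $x$, the map $\Phi^\theta$ is admissible and $P^\theta$ is slow. For $1\le|b|\le m$, both $r^{|b|}\partial_y^bP^\theta$ and $t^{-1}r^{|b|}\partial_y^b\Phi^\theta$ are $t^\eps$ times slow functions. Therefore, for any smooth $G$,
\begin{equation}\label{eq:chain}
r^{|b|}\partial_y^b\big[P^\theta G(\Phi^\theta)\big]=t^\eps\sum_{|\nu|\le m}c_{b,\nu}\,t^{|\nu|}(\partial^\nu G)(\Phi^\theta),\qquad1\le|b|\le m,
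\end{equation}
with slow coefficients $c_{b,\nu}$.

\medskip\noindent\emph{The feedback.}
From now on we substitute $x=\gamma(z)$ in all integrands and omit the argument $z$. Let $U_k$ be given by \eqref{eq:U} with $f_k,Y_k$ in place of $f,Y$. Piola's identity gives
\begin{align*}
(\dv F_k)(\Phi^0)\det\partial_y\Phi^0&=\dv_y\big(P^0F_k(\Phi^0)\big),\\
\partial_\theta\big(f_k(\Phi^\theta)\det\partial_y\Phi^\theta\big)&=\dv_y\big(f_k(\Phi^\theta)P^\theta w_k\big).
\end{align*}
It follows that
\begin{equation}\label{eq:incr}
U_k(\cdot,z)-U_{k-1}(\cdot,z)=\dv_y\sum_i\Big(N_i(z)+\big(B_i(z)+R_i(z)\big)\wt\eta_i\Big),
\end{equation}
where
\begin{align*}
N_i(z)&=\int_0^z\chi_i\,P^0F_k(\Phi^0),\qquad B_i(z)=\int_0^z\chi_i\,(\sigma f_k)(\Phi^0)P^0,\\
R_i(z)&=\int_0^z\chi_i\,\sigma(\Phi^0)\int_0^1\big(f_k(\Phi^\theta)P^\theta-f_k(\Phi^0)P^0\big)\ud\theta.
\end{align*}
We write $N_i,B_i,R_i$ for the values at $z=1$, and put $D_i=\int_0^1\chi_i(\sigma g)(\Phi^0)$. Uniformly in $z$, and for $1\le|b|\le m$,
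\begin{equation}\label{eq:BR}
\begin{gathered}
|B_i(z)|\lesssim D_i\lesssim\delta L\le t^{1+\eps},\\
r^{|b|}|\partial_y^bB_i(z)|\lesssim t^\eps D_i,\qquad|R_i(z)|_m\lesssim t^{\beta-4\eps}D_i.
\end{gathered}
\end{equation}
The bounds for $B_i$ and $D_i$ come from \eqref{eq:par}, \eqref{eq:size} and \eqref{eq:chain}. For $R_i$, differentiate $f_k(\Phi^\theta)P^\theta$ in $\theta$. This produces a factor $w_k/t$ or $\partial_yw_k$, whose norm $\|\cdot\|_m$ is $O(t^{\beta-4\eps})$. Then use \eqref{eq:chain} together with $t^{|\nu|}|\partial^\nu f_k(\Phi^\theta)|\le g(\Phi^0)$ for $|\nu|\le m+1$, which holds because $|w_k|\le t$.

We can now specify the controls. Fix $\kappa\in C_c^\infty(\R^d)$ with integral one and vanishing moments of orders $1,\ldots,m$. Set $M_0=\cdots=M_4=0$ and define recursively
\begin{equation}\label{eq:feed}
\begin{gathered}
\eta_i=-1_{A_i}M_i/t,\qquad\wt\eta_i=\kappa_{rt^\eps}*\eta_i,\\
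M_{i+5}=M_i+N_i+B_i\eta_i+R_i\wt\eta_i.
\end{gathered}
\end{equation}
Here $A_i$ is the event that $\|M_j\|_{m-1}\le t^{s+1-\eps}$ for all $j\le i$. Thus $M_i$ records the error accumulated in one residue class modulo $5$, and $\eta_i$ pushes it towards zero. The smoothing by $\kappa$ restores lost derivatives, as in a Nash iteration.

Among the controls of stage $k$, the term $R_i$ involves only $\wt\eta_{i-1},\wt\eta_i,\wt\eta_{i+1}$. So the recursion is well defined and $M_{i+5}$ is $\F_{(i+1)L}$-measurable. Since $\|\eta_i\|_{m-1}\le t^{s-\eps}$, we obtain \eqref{eq:ctrl}, and also
\begin{equation}\label{eq:moll}
\|\eta_i-\wt\eta_i\|_3\lesssim t^{\eps(m-4)}t^{s-\eps}\le t^{s+1}.
\end{equation}

\medskip\noindent\emph{Stability.}
We claim that, with probability at least $1-t$,
\begin{equation}\label{eq:good}
\|M_i\|_{m-1}\le t^{s+1-\eps}\quad\text{and}\quad\sup_z\|N_i(z)\|_{m-1}\le t^{s+1}\qquad\text{for all }i.
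\end{equation}
Fix an integer $p$ with $2\eps p\ge2d+4$. Fix $y$ and $i$, and write $\E'=\E_{(i-2)L}$. Define
\[
X_i=t^{-s-1}\big(r^{|b|}\partial^bM_i(y)\big)_{|b|\le m},\qquad\vartheta=\frac1t\,\E'\int_0^1\chi_i\,(\sigma f)(\Phi^0).
\]
Then $0\le\vartheta\lesssim t^\eps$. On the support of $\chi_i$ the map $\Phi^0$ is known at time $(i-2)L$, so Lemmas \ref{lem:var} and \ref{lem:pos} apply. Since $\int\varphi=1$ and $P^0$ is close to $I$, for large $k_0$ they give
\begin{equation}\label{eq:drift}
\E'D_i/t\lesssim\vartheta+O(t^\infty),\qquad|\E'B_i/t-\vartheta I|\le\vartheta/4+O(t^\infty).
\end{equation}

Write $\jb X=(1+|X|^2)^{1/2}$. On the event $A_i$, Leibniz's rule, \eqref{eq:ctrl} and \eqref{eq:BR} give
\[
Z:=X_{i+5}-X_i=-t^{-1}B_iX_i+Z'+Z'',\qquad|Z''|\lesssim t^\eps\,\frac{D_i}t\jb{X_i}.
\]
Here $B_i$ acts on each block of $X_i$, and $Z'=t^{-s-1}(r^{|b|}\partial^bN_i(y))_{|b|\le m}$. For the contribution of $R_i\wt\eta_i$ to $Z''$ we used $\beta-7\eps\ge\eps$.

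By \eqref{eq:chain} and \eqref{eq:size}, each entry of $Z'$ is $t^{-s}\delta$ times a finite sum of integrals covered by Lemma \ref{lem:avg}. Their fast factors are the components of $\delta^{-1}t^{|\nu|-1}\partial^\nu F_k$, and their integrands satisfy $|H|^2\lesssim\chi_i(\sigma g)(\Phi^0)/\delta$. With \eqref{eq:par} and \eqref{eq:drift} we get $\E'Z'=O(t^\infty)$ and
\begin{align}
\E'|Z'|^2&\lesssim\rho\,\delta L^{-\beta}t^{-2s}\,\E'D_i+O(t^\infty)\lesssim t^\eps\vartheta+O(t^\infty),\label{eq:two}\\
\E'\sup_z\big(t^{-s-1}|N_i(z)|_m\big)^{2p}&\lesssim\big(t^{-2s}\delta^2\rho L^{1-\beta}\big)^p\le t^{2\eps p}.\label{eq:high}
\end{align}
The point of \eqref{eq:two} is that the variance of the error is much smaller than the damping rate $\vartheta$, even where $f$, and hence $\vartheta$, is small.

Collecting these bounds and recalling that $D_i/t\lesssim t^\eps$, we have on $A_i$
\begin{align*}
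X_i\cdot\E'Z&\le-\tfrac34\vartheta|X_i|^2+\big(Ct^\eps\vartheta+O(t^\infty)\big)\jb{X_i}^2,\\
\E'|Z|^2&\lesssim\big(t^\eps\vartheta+O(t^\infty)\big)\jb{X_i}^2,\qquad\E'|Z|^{2p}\lesssim t^{2\eps p}\jb{X_i}^{2p}.
\end{align*}
Insert them in the elementary inequality
\[
\jb{X+Z}^{2p}\le\jb X^{2p}+2p\jb X^{2p-2}X\cdot Z+C_p\big(\jb X^{2p-2}|Z|^2+|Z|^{2p}\big).
\]
For large $k_0$ this yields, on $A_i$,
\begin{align*}
\E'\jb{X_{i+5}}^{2p}&\le(1+t)\jb{X_i}^{2p}+p\vartheta\jb{X_i}^{2p-2}\big(1-|X_i|^2\big)\\
&\le(1+t)\jb{X_i}^{2p}+C.
\end{align*}
The events $A_i$ decrease, $A_i\in\F_{(i-2)L}$, and there are $O(1/t)$ indices. By iteration, $\E\big[1_{A_i}\jb{X_{i+5}}^{2p}\big]\lesssim1/t$ for all $i$ and $y$.

Since $2p>d$, Sobolev's embedding on balls of radius $r$ gives
\[
\|M\|_{m-1}^{2p}\lesssim r^{-d}\int_{[0,1]^d}|M|_m^{2p}\ud y
\]
for periodic $M$. By Markov's inequality,
\[
\mathbb P\big(A_i\cap\{\|M_{i+5}\|_{m-1}>t^{s+1-\eps}\}\big)\lesssim t^{2\eps p-1}r^{-d}\le t^3.
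\]
If the first bound in \eqref{eq:good} fails, then looking at the least index where it fails shows that one of these $O(1/t)$ events occurs. The second bound follows in the same way from \eqref{eq:high}, Sobolev's embedding and Markov's inequality. This proves the claim.

\medskip\noindent\emph{Passage to the limit.}
As $\sum_{k>k_0}2^{-k}<1$, we can fix an outcome for which $\gamma\in C^{1,\beta_0}$ and \eqref{eq:good} holds at every stage. Consider the sum in \eqref{eq:incr}. By \eqref{eq:feed}, the terms with $(i+1)L\le z$ add up to five consecutive $M_i$ plus $\sum B_i(\wt\eta_i-\eta_i)$. At most two other terms are nonzero. By \eqref{eq:BR}, \eqref{eq:moll} and \eqref{eq:good}, the whole sum is $O(t^{s+1-2\eps})$ in the norm $\|\cdot\|_3$. Hence
\[
\sup_z\|U_k(\cdot,z)-U_{k-1}(\cdot,z)\|_{C^{1,\beta_0}}\lesssim t^{s+1-2\eps}r^{-2-\beta_0}\le t^{5\eps}.
\]

The function $(x,y,z)\mapsto\sigma(x,z)\sum_i\chi_i(z)\wt\eta_i(y)$ has derivatives of order $j\le2$ bounded by $Ct^{s-3\eps}r^{-j}$. So its $C^{1,\beta_0}$ norm is also $O(t^{5\eps})$. The chain rule in \eqref{eq:Phi} shows first that $\sup_k\|DY_k\|_\infty<\infty$, and then that
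\[
\|Y_k-Y_{k-1}\|_{C^{1,\beta_0}}\lesssim t^{5\eps}\big(1+[DY_{k-1}]_{C^{\beta_0}}\big).
\]
Thus $Y_k$ converges in $C^{1,\beta_0}$, jointly in $(y,z)$, to a map $Y$ with $|\partial_yY-I|\le1/2$. Consequently $U_k$ converges uniformly to the function $U$ in \eqref{eq:U}.

Since $U_{k_0}$ is smooth in $y$, the function $U(\cdot,z)$ is $C^{1,\beta_0}$ uniformly in $z$. By \eqref{eq:U} and $\beta_0<\alpha$, the derivative $\partial_zU$ is jointly $C^{\beta_0}$. Finally, for a unit vector $e\in\R^d$ and $h=z'-z>0$, Taylor's formula in $y$ gives
\[
h\big(\partial_eU(y,z')-\partial_eU(y,z)\big)=\int_z^{z'}\big(\partial_zU(y+he,\zeta)-\partial_zU(y,\zeta)\big)\ud\zeta+O(h^{1+\beta_0}).
\]
The right side is $O(h^{1+\beta_0})$. So $U\in C^{1,\beta_0}$, and part (1) is proved.

\subsection{The case of large exponents}
Suppose that $\beta\in(0,1)$, $s=1+\beta$ and $\mu$ satisfy \eqref{eq:mu} and
\begin{equation}\label{eq:obs}
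\alpha<s-\frac{1-\mu}s-\frac\mu2.
\end{equation}
We construct a nonnegative $f\in C^\alpha$, supported in $B(0,2)$, such that \eqref{eq:J} has no solution in $C^{1,\beta'}(\overline{B(0,2)})$ for any $\beta'\in(\beta,1]$.

\medskip\noindent\emph{The density.}
For small $t$, take $J,\ell,Q$ and $G_j$ from Lemma \ref{lem:signs}. With a fixed nonzero $\chi\in C_c^\infty(0,1)$, $0\le\chi\le1$, put
\[
G(x,z)=\sum_{0\le j<J}\chi(Jz/\ell-j)\,G_j(x).
\]
This function is supported in $Q\times[0,\ell]$ and $|G|\le1$. Also $|\nabla G|\lesssim1/t$, because $\ell/J=t\ell^{-\beta}\ge t$.

We do not know the direction of the level curves of a solution, so we use many sheared copies of $G$. Let $h=\ell^{(1-\beta)/2}$, so that $h\to0$ and $\ell/h=o(\ell^\beta)$. An \emph{array} is the function
\[
\sum_pG(x-p-zp/h,\,z),\qquad p\in10\ell\,\Z^d\cap[-3h,3h]^d.
\]
Its terms have disjoint supports contained in $(-4h,4h)^n$.

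For $k\ge1$ let $\Sigma_k$ be the sphere of radius $1+2^{-k}$ about the origin. Choose smooth cutoffs $0\le\zeta_k\le1$ with disjoint supports in $B(0,2)\setminus B(0,1)$, such that $\zeta_k=1$ within distance $2^{-k-4}$ of $\Sigma_k$ and $|\nabla\zeta_k|\lesssim2^k$. Take $t=t_k\le2^{-k}$ so small that Lemma \ref{lem:signs} applies and $8n^2h\le2^{-k-4}$.

Tile $\R^n$ by cubes of side $8nh$. In each tile meeting $\Sigma_k$, place $n$ disjoint translated arrays, one for each choice of the coordinate that plays the role of $z$. Let $\Gamma_k$ be the sum of all these arrays. With a fixed nonzero $0\le f_0\in C_c^\infty(B(0,1))$, set
\[
f=f_0+\sum_kt_k^\alpha(\zeta_k+\Gamma_k).
\]
The summands are nonnegative, have disjoint supports and are uniformly bounded in $C^\alpha$. Hence $0\le f\in C^\alpha$.

\medskip\noindent\emph{Finding an aligned copy.}
Suppose that $u=(V,u_n)\in C^{1,\beta'}$ solves \eqref{eq:J}, where $V=(u_1,\ldots,u_d)$. Constants may now depend on $u$ but not on $k$, and we let $k\to\infty$. By Stokes' theorem,
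\[
\Big|\int_{\Sigma_k}u_n\ud u_1\wedge\cdots\wedge\mathrm du_d\Big|\ge\int f_0>0.
\]
So at some point of $\Sigma_k$ the largest $d\times d$ minor of $DV$ has modulus $\gtrsim1$. Let $z$ be the variable omitted in this minor. By Cramer's rule, at that point
\[
v:=-(\partial_xV)^{-1}\partial_zV\in[-1,1]^d.
\]

In the tile containing this point, take the array with this choice of $z$ and centre the coordinates at it. For large $k$, throughout the tile $(\partial_xV)^{-1}$ is bounded, $v$ takes values in $[-2,2]^d$, and $[v]_{C^{\beta'}}\lesssim1$. By Brouwer's theorem the map $x\mapsto hv(x,0)$ has a fixed point in $[-2h,2h]^d$. The nearest index $p$ of the array satisfies
\[
|p/h-v(p,0)|\lesssim\ell/h+\ell^{\beta'}=o(\ell^\beta).
\]

Compose $u$ with the volume preserving map $(x,z)\mapsto(x+p+zp/h,z)$. Then replace $V$ by $\partial_xV(0)^{-1}(V-V(0))$, and multiply $u_n$ by the constant that restores the Jacobian. The $C^{1,\beta'}$ norm stays bounded and $V(0)=0$. On $Q\times[0,\ell]$ we now have
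\begin{equation}\label{eq:al}
\begin{gathered}
\det Du=t^\alpha(1+G),\\
\partial_xV=I+o(1),\qquad[\partial_xV]_{C^\beta}=o(1),\qquad\partial_zV=o(\ell^\beta).
\end{gathered}
\end{equation}

\medskip\noindent\emph{The contradiction.}
By \eqref{eq:al}, for $0\le\tau\le1$ the tuple
\[
\bV^\tau=\big(V(\cdot,(j+\tau)\ell/J)\big)_{0\le j<J}
\]
belongs to $\mathcal V^J$, and $\|\bV^\tau-\bV^0\|_\infty=o(\ell^s/J)=o(t)$. Let $\theta$ be given by Lemma \ref{lem:signs} for $\bV^0$. Then
\[
\int_{Q\times[0,\ell]}G\,\Theta_\theta(V)=\frac\ell J\int_0^1\chi(\tau)S(\bV^\tau,\theta)\ud\tau\gtrsim J^{-1/2}\ell^n.
\]
For fixed $z$, substitute $y=V(x,z)$. The Jacobian of this substitution is $C^\beta$, the function $\Theta_\theta$ is supported in $\frac34Q$, and $\int\omega=0$. Therefore
\[
\int_{Q\times[0,\ell]}\Theta_\theta(V)=O(t^\beta\ell^n)=o(J^{-1/2}\ell^n),
\]
since $\mu<2\beta$. Adding the last two estimates gives
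\begin{equation}\label{eq:low}
\int_{Q\times[0,\ell]}\Theta_\theta(V)\det Du\gtrsim t^\alpha J^{-1/2}\ell^n.
\end{equation}

On the other hand, write $u_n(x,z)=U(V(x,z),z)$. Then $\det Du=\partial_zU\det\partial_xV$, and $U(\cdot,z)$ is bounded in $C^{1,\beta}(\frac34Q)$. As $\omega$ annihilates affine functions, the left side of \eqref{eq:low} equals
\[
\int\Theta_\theta(y)\big(U(y,\ell)-U(y,0)\big)\ud y=O(t^s\ell^d).
\]
Thus $t^\alpha J^{-1/2}\ell\lesssim t^s$ along $t=t_k\to0$. This means that $\alpha+\mu/2+(1-\mu)/s\ge s$, contrary to \eqref{eq:obs}.

\medskip\noindent\emph{Choice of exponents.}
Let $n\ge4$ and $\alpha/(3-\alpha)<\beta<1/2$. As $\mu\uparrow2\beta$, the right side of \eqref{eq:obs} tends to $3\beta/s>\alpha$. So the construction applies for a sequence $\beta_j\downarrow\beta_*=\alpha/(3-\alpha)$.

For $n=2,3$, note that as $\mu\downarrow0$ the right side of \eqref{eq:obs} tends to $\beta+\beta/(1+\beta)$. This exceeds $\alpha$ for some $\beta=\beta_*<\alpha$, and we take $\beta_j=\beta_*$ for all $j$.

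In both cases, rescale the density constructed for $\beta_j$ into a ball $\mathcal B_j$, where the balls $\mathcal B_j$ are disjoint and converge to the origin. Multiply these densities by positive constants so small that their sum converges in $C^\alpha$. A $C^{1,\beta'}$ solution for the sum near the origin, with $\beta'>\beta_*$, would restrict to a solution on $\overline{\mathcal B_j}$ for some $j$ with $\beta_j<\beta'$. After rescaling, this is impossible. Part (2) follows, and Theorem \ref{thm:main} is proved.

\begin{rem}\label{rem:low}
For $n=2,3$ one may let $\mu\uparrow d\beta/s$ in \eqref{eq:obs}. The right side then tends to $(n+3)\beta/2+O(\beta^2)$. So in these dimensions the optimal exponent lies between $\alpha/(3-\alpha)$ and $2\alpha/(n+3)+O(\alpha^2)$ as $\alpha\to0$. We do not know its exact value.
\end{rem}

\end{document}
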